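\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\trdeg}{trdeg}
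\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Zero sets of exponential polynomials]
{Irreducible components of the zero set of an exponential polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider exponential polynomials $\sum a_je^{p_j}$ on $\CC^d$, with arbitrary
complex polynomials as coefficients and exponents. We show that the zero set of an
irreducible one has at most one irreducible component that is not algebraic. Hence,
up to algebraic zeros and poles, every entire factor of an exponential polynomial is
an exponential polynomial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\CE$ be the ring of exponential polynomials on $\CC^d$, that is, of finite sums
$\sum a_je^{p_j}$ with $a_j,p_j\in\CC[z_1,\dots,z_d]$. Ritt \cite{R1} developed a
factorization theory for exponential sums in one variable, and it extends to $\CE$
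(see \cite{EP,DT}). This theory is purely algebraic, and one would like to know how it
compares with factorization into entire functions.

In \cite{R2} Ritt shows that an entire quotient of two exponential sums is an
exponential sum. Versions in several variables, for linear exponents, are due to
Berenstein and Dostal \cite{BD} and to Avanissian and Gay \cite{AG}; see also
Berenstein and Yger \cite{BY}. For polynomial exponents, Guo, Sun and Wang \cite{GSW}
prove that an entire function of one variable which is integral over $\CE$ lies in the
fraction field of $\CE$.

These division and root theorems start from a function that is known to be algebraic
over $\CE$. They leave open the question about arbitrary entire factors: \emph{if $F$
is irreducible in $\CE$, is its zero set irreducible as an analytic set?} Algebraic
components can split off (see Section~\ref{sec:example}), and we prove that nothing
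else can. We know of no such result in the literature, even for exponential sums with
constant coefficients. Call an irreducible analytic hypersurface \emph{transcendental}
if it is not algebraic.

\begin{thm}\label{thm:intro}
Let $F$ be an irreducible element of $\CE$. Then the zero set of $F$ has at most one
transcendental irreducible component, and $F$ vanishes along it to order one.
\end{thm}

\begin{cor}\label{cor:intro}
Every nonzero $F\in\CE$ can be written as $F=F_0F_1^{e_1}\cdots F_r^{e_r}$ in $\CE$ so
that:
\begin{enumerate}[(i)]
\item $F_0$ has no transcendental component, while $F_1,\dots,F_r$ are irreducible and
have one each, these being distinct.
\item Every entire function dividing $F$ has the form $gF_1^{k_1}\cdots F_r^{k_r}$,
where $0\le k_i\le e_i$ and $g$ is a meromorphic function whose divisor has only
algebraic components.
\end{enumerate}
\end{cor}

No reality assumption is made on the exponents, and the Laurent polynomial underlying
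$F$ may have arbitrary singularities.

For the proof it is better to forget the ambient space. Let $V$ be a smooth irreducible
complex variety with regular functions $x_1,\dots,x_n$ and units $y_1,\dots,y_n$. A
\emph{main component} is an irreducible component of the analytic set
\[
\{y_1=e^{x_1},\dots,y_n=e^{x_n}\}\subseteq V
\]
that is Zariski dense in $V$. The number of main components does not change when $V$
is shrunk. The tuple $y$ is \emph{Kummer generic} in a field $K$ if, for every prime
$\ell$, a monomial $y^m$ is an $\ell$-th power in $K$ only when $m\in\ell\ZZ^n$.

\medskip
\noindent\textbf{Main Theorem} [see Section~\ref{sec:mainproof}].
\emph{Suppose that $y$ is Kummer generic in $K=\CC(V)$ and that one of the following
holds.
\begin{enumerate}[(a)]
\item $y_1,\dots,y_n$ are algebraically independent over $\CC(x)$.
\item $K=k(y)$ for a subfield $k\supseteq\CC(x)$ with $\trdeg(K/k)=n-1$.
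\end{enumerate}
Then $V$ has at most one main component.}
\medskip

This is a Bertini theorem for the graph of exponentiation, to be compared with the
toric Bertini theorem of Fuchs, Mantova and Zannier \cite{FMZ} for algebraic subtori.

The proof has three steps. In the first (Section~\ref{sec:multiplier}) we construct
entire functions of arbitrarily small exponential type which are small wherever the
graph of exponentiation comes close to a given degenerate variety. They absorb the
places where $V$ is nearly tangent to the graph. In the second
(Section~\ref{sec:relations}) we show that the linear relations among twisted $L^2$
forms on a hypersurface of a torus are generated by local ones. In the third
(Sections~\ref{sec:poles} and~\ref{sec:completing}) we use these forms as residues
along a single transcendental component. The local relations then force an
exponential polynomial with slowly growing coefficients to separate this component
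from the others, and this contradicts irreducibility.

Several ingredients are adapted from elsewhere. The complex in the second step is a
periodic form of the cellular resolutions of Jow and Miller \cite{JM}. The jet count
in the first step is familiar from value distribution theory (see \cite{NWY}).
Covering the ends of a variety by finitely many families of cosets, as in
Section~\ref{sec:ends}, is a multiplicative counterpart of the use of asymptotic flats
in \cite{PS}. Deducing connectedness from the vanishing of $H^1$ of a negative line
bundle is classical (see \cite{Ram}).

\section{Preliminaries}

\subsection{Degenerate varieties}
Let $\GG_n=\CC^n\times(\CC^*)^n$, with coordinates $(x,y)$. We write
\[
\theta_i=\frac{dy_i}{y_i}-dx_i,\qquad \theta=\theta_1\wedge\dots\wedge\theta_n,\qquad
h(x)=\sum_i|\re x_i|,\qquad \la x\ra=2+|x|.
\]
A saturated sublattice $Q\subseteq\ZZ^n$ with basis $m_1,\dots,m_r$ gives a quotient
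map $q_Q\colon\GG_n\to\GG_r$, $(x,y)\mapsto(m_j\cdot x,\,y^{m_j})_j$. A tuple $x$ of
functions is \emph{free} if no $m\cdot x$ with $0\ne m\in\ZZ^n$ is constant. The
letter $C$ denotes constants which may change from line to line.

\begin{defn}
An irreducible subvariety $Y\subseteq\GG_n$ is \emph{degenerate} if
$\dim q_Q(Y)<\rk Q$ for some $Q$, and \emph{induced} if this holds for some
$Q\ne\ZZ^n$. An algebraic set is degenerate if all its components are.
\end{defn}

Thus degenerate means not rotund, in the terminology that grew out of \cite{Z}.
Subvarieties of a degenerate variety are degenerate, and $\theta$ vanishes on them.

\begin{fact}[{\cite[Theorem 3]{Ax}}]\label{fact:ax}
Let $\Delta$ be a set of derivations of a field of characteristic zero, with constant
field $k$. Suppose that $\partial y_i/y_i=\partial x_i$ for all $\partial\in\Delta$
and that $x_1,\dots,x_n$ are $\QQ$-linearly independent modulo $k$. Then
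$\trdeg(k(x,y)/k)\ge n+\rk(\partial x_i)_{\partial,i}$.
\end{fact}

\begin{lem}\label{lem:rank}
Let $Y\subseteq\GG_n$ be irreducible and let $r$ be the generic rank of
$\theta_1,\dots,\theta_n$ on $Y$. If $r<n$ then $Y$ is degenerate. If also $r<\dim Y$
then $Y$ is induced.
\end{lem}
\begin{proof}
Let $\Delta$ be the space of derivations of $\CC(Y)/\CC$ annihilated by all
$\theta_i$, let $k$ be its constant field, and let $Q=\{m: m\cdot x\in k\}$. Then
$y^m\in k$ for $m\in Q$. An element of $\Delta$ is determined by its values on $x$,
and $\dim\Delta=\dim Y-r$. Fact~\ref{fact:ax}, applied to a complement of $Q$, gives
\[
\dim Y-\trdeg k\ge n-\rk Q+\dim Y-r .
\]
So $\dim q_Q(Y)\le\trdeg k<\rk Q$. If $\Delta\ne0$ then $Q\ne\ZZ^n$.
\end{proof}

\begin{lem}\label{lem:ax}
Let $Z$ be an irreducible, locally closed analytic subset of an algebraic variety.
Let $x,y$ be $n$-tuples of regular functions such that $y=e^x$ on $Z$ and $x$ is free
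on $Z$. Then the Zariski closure of $Z$ has dimension at least $n+\dim Z$, and
$(x,y)(Z)$ lies in no degenerate variety.
\end{lem}
\begin{proof}
If $dx$ has rank $r$ on $Z$, then $\trdeg\CC(x,y)\ge n+r$ on $Z$ by
Fact~\ref{fact:ax}. There are $\dim Z-r$ further rational functions whose
differentials on $Z$ are independent modulo $dx$, and these are algebraically
independent over $\CC(x,y)$. For the last assertion apply Fact~\ref{fact:ax} to
each $q_Q(x,y)$.
\end{proof}

\subsection{Growth estimates}
For a point $\zeta$ of an affine variety, $\|\zeta\|$ denotes $2$ plus its norm in a
fixed closed embedding. We use {\L}ojasiewicz's inequality in the following form.

\begin{lem}\label{lem:loj}
Let $f\ge0$, $0\le g\le1$ and $r\ge2$ be semialgebraic functions on a semialgebraic
set. Suppose that $g\to0$ along every sequence on which $f\to0$ and $r$ is bounded.
Then $g^A\le Cr^Af$ for some $A,C\ge1$.
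\end{lem}
\begin{proof}
The function $t\mapsto\min(1,\inf\{f: g\ge t,\ r\le1/t\})$ is positive, monotone and
semialgebraic on $(0,1/2]$, so it is at least $t^A/C$. Take $t=g/r$.
\end{proof}

On $\GG_n$ put $\rho((x,y),(x',y'))=|x-x'|+|(y_i/y'_i-1)_i|$. For an algebraic set $Y$
let $\rho_Y(\zeta)=\min(1,\inf_{\zeta'\in Y}\rho(\zeta,\zeta'))$. This function is
semialgebraic, and
\begin{equation}\label{eq:dist}
\begin{gathered}
\rho_{Y\cup Y'}\ge\rho_Y\rho_{Y'},\qquad
\rho_{q_Q^{-1}(Y)}\asymp\rho_Y\circ q_Q,\\
\rho_Y(\zeta)\le C\bigl(\rho(\zeta,\zeta')+\rho_Y(\zeta')\bigr).
\end{gathered}
\end{equation}

\subsection{Vanishing theorems}
We abbreviate plurisubharmonic to psh, and simple normal crossing to snc.

\begin{fact}[{Kawamata--Viehweg, see \cite[\S5]{EV}, \cite[Chapter 9]{Laz}}]
\label{fact:kv}
Let $L$ be a $\QQ$-divisor with snc support on a smooth projective variety $W$ over an
algebraically closed field of characteristic zero.
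\begin{enumerate}
\item If $L$ is nef of numerical dimension $p$, then
$H^j(W,K_W+\lceil L\rceil)=0$ for $j>\dim W-p$.
\item If $\pi\colon W'\to W$ is a log resolution of $L$, then
$R\pi_*\CO(K_{W'}+\lceil\pi^*L\rceil)=\CO(K_W+\lceil L\rceil)$.
\end{enumerate}
\end{fact}

\begin{fact}[{see \cite[Chapters III and VIII]{Dem}}]\label{fact:L2}\leavevmode
\begin{enumerate}
\item If $\psi$ is psh on $\CC^n$ and $\psi(x_0)>-\infty$, then there is an entire
function $\Psi$ with $\Psi(x_0)=1$ and $\int|\Psi|^2e^{-\psi}\la x\ra^{-C}<\infty$.
\item Let $X$ have dimension $d\ge2$, and let $\phi$ be smooth with
$i\partial\bar\partial\phi$ a complete K\"ahler metric. If $f$ is a
$\bar\partial$-closed $(0,1)$-form with $\int|f|^2e^{\phi}<\infty$ in this metric,
then $f=\bar\partial v$ with $\int|v|^2e^{\phi}<\infty$.
\end{enumerate}
\end{fact}

The sign of the weight in (2) is not a misprint. For the metric $e^{\phi}$ the
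curvature operator on $(0,1)$-forms is multiplication by $d-1>0$, so
\cite[Theorem VIII.4.5]{Dem} applies.

\section{Entire functions that are small near a degenerate variety}
\label{sec:multiplier}

\begin{prop}\label{prop:mult}
Let $Y\subseteq\GG_n$ be degenerate and let $N,\varepsilon>0$. Let $Z$ and $x$ be as
in Lemma~\ref{lem:ax}. There is an entire function $\Psi$ on $\CC^n$, not identically
zero on $x(Z)$, with
\[
|\Psi(x)|\le C\la x\ra^Ce^{\varepsilon h(x)}\rho_Y(x,e^x)^N .
\]
\end{prop}

We deduce this from a statement about psh functions.

\begin{lem}\label{lem:psh}
For $Y$ degenerate and $\varepsilon>0$ there is a psh function $\psi$ on $\CC^n$ with
\begin{equation}\label{eq:psi}
\psi(x)\le\log\rho_Y(x,e^x)+\varepsilon h(x)+C\log\la x\ra,
\end{equation}
whose polar set is covered by countably many sets $\{x:(x,e^x)\in Y'\}$ with $Y'$
degenerate.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
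Take $\psi$ for $\varepsilon/(N+n)$. By Lemma~\ref{lem:ax} and Baire's theorem, $\psi$
is finite at a point of $x(Z)$. Apply Fact~\ref{fact:L2}(1) to $2(N+n)\psi$ at that
point. The bound follows from the mean value inequality on the ball of radius
$\rho_Y(x,e^x)$ about $x$, using \eqref{eq:dist}.
\end{proof}

The rest of the section proves Lemma~\ref{lem:psh}, by induction on $n$ and then on
$\dim Y$. For $Y=\varnothing$ take $\psi=0$. By \eqref{eq:dist} we may assume that $Y$
is irreducible and not induced, so $\dim Y<n$.

\subsection{Auxiliary polynomials}
Write $(x,y)+t=(x+t,ye^t)$ for $t\in\CC^n$, and let
$\partial_i=\partial/\partial x_i+y_i\,\partial/\partial y_i$ be the corresponding
derivations. Fix an integer $L\ge8/\varepsilon$, let $\delta$ be large and put
$T=L\delta$. The polynomials in $(x,y)$ of degree at most $\delta$ form a space of
dimension $\asymp\delta^{2n}$, stable under the $\partial_i$. Asking that
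$\partial^\kappa R$ vanish on $Y$ for all $|\kappa|<T+\delta$ imposes
$O(\delta^{2n-1})$ linear conditions. So we can fix a solution $R\ne0$. Put
\[
M=\max_{|\kappa|\le\delta}|\partial^\kappa R|,\qquad Y_*=\{M=0\}\supseteq Y .
\]

The set $Y_*$ is degenerate. Otherwise, by Lemma~\ref{lem:rank}, the map
$(\zeta,t)\mapsto\zeta+t$ from $Y_*\times\CC^n$ to $\GG_n$ would be a submersion at
some smooth point $(\zeta,0)$. Then $R$ would vanish at $\zeta$ to order greater than
its degree.

Stratify $Y_*$ into smooth irreducible pieces on which $\theta_1,\dots,\theta_n$ have
constant rank. If this rank is less than the dimension of the piece, then the closure
of the piece is induced, so it does not contain $Y$. Hence for general $\zeta\in Y$ no
curve germ through $\zeta$ in $\zeta+\CC^n$ lies in $Y_*$. That is, $t=0$ is an
isolated zero of $M(\zeta+t)$. So for some $\mu$, every monomial of degree $\mu$ in $t$
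belongs to the ideal of the functions $\partial^\kappa R(\zeta+t)$, $|\kappa|\le\delta$,
modulo terms of degree $\mu+1$. For each $\mu$ this condition on $\zeta$ is
constructible. Therefore one $\mu$ works on a dense open subset of $Y$, with
coefficients regular in $\zeta$.

Let $E$ be a tuple of generators of the ideal of $Y$. By Lemma~\ref{lem:rank} the
$\theta_i$ have rank $\dim Y$ on $Y$. So for general $\zeta\in Y$ the map
$t\mapsto E(\zeta+t)$ has injective differential at $0$.

Taylor's formula now gives a smooth affine dense open set $Y^\circ\subseteq Y$ and
$c\ge1$ with the following property. Let $\zeta\in Y^\circ$ and $s=\|\zeta\|$, let
$\zeta'\in\GG_n$ satisfy $\eta=\rho(\zeta',\zeta)\le s^{-c}$, and let
$|t|,|t'|\le2s^{-c}$. Then
\begin{gather}
s^{-c}|t|^\mu-s^c\eta\le M(\zeta'+t)\le s^c(|t|^T+\eta),\label{eq:M}\\
|t-t'|\le s^c|E(\zeta'+t)-E(\zeta'+t')|,\qquad |E(\zeta')|\le s^c\eta.\label{eq:E}
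\end{gather}
The psh function $\psi_0(x)=T^{-1}\log M(x,e^x)$ is at most $h(x)/L+C\log\la x\ra$.

\subsection{Sharpening the poles}
Put $a=c+(c+1)\mu+1$ and $b=2a+2c+4$, and take $B$ large compared with $bT$. Call
$(x,\zeta)\in\CC^n\times Y^\circ$ a \emph{close pair} if
$\rho((x,e^x),\zeta)\le\|\zeta\|^{-B}$, and attach to it the open ball of radius
$\|\zeta\|^{-c}$ about $x$. Choose close pairs $(x^j,\zeta^j)$ with disjoint balls
successively, each time with $s_j=\|\zeta^j\|$ as small as possible. By compactness
the minimum is attained, and only finitely many $s_j$ lie below any bound. So for
every close pair $(x,\zeta)$ there is $j$ with $s_j\le\|\zeta\|$ and
$|x-x^j|\le2s_j^{-c}$.

Let $p^j$ minimize $|E(p,e^p)|$ on the ball $|p-x^j|\le2s_j^{-c}$. By \eqref{eq:E},
\begin{equation}\label{eq:centre}
|x-p^j|\le2s_j^c\,|E(x,e^x)|\qquad\text{for }|x-x^j|\le2s_j^{-c}.
\end{equation}
In particular $|x^j-p^j|\le2s_j^{2c-B}$. Put
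$\phi_j(x)=\frac12\log|x-p^j|-a\log s_j$. By \eqref{eq:M},
\begin{align*}
\psi_0&\ge-a\log s_j>\phi_j&&\text{on }|x-x^j|=\tfrac12s_j^{-c},\\
\psi_0&\le(c+1-b)\log s_j<\phi_j&&\text{on }|x-x^j|=s_j^{-b}.
\end{align*}
Define $\psi_1$ to be $\phi_j$ inside the smaller sphere, $\max(\psi_0,\phi_j)$
between the two spheres, and $\psi_0$ elsewhere. It is psh away from the points where
infinitely many balls accumulate. At those points it tends to $-\infty$, because
$s_j\to\infty$ and $M(x^j,e^{x^j})\to0$. Hence $\psi_1$ is psh everywhere. We have
$\psi_1\le\max(\psi_0,0)$, and the only new poles are the points $p^j$.

\subsection{The ends of $Y^\circ$}\label{sec:ends}
Embed $Y^\circ$ in a smooth variety $\bar Y$ so that $x\colon\bar Y\to\CC^n$ is proper
and $\bar Y\smallsetminus Y^\circ$ is an snc divisor. Let $S$ be an open stratum of
this divisor, of codimension $k\ge1$. Let $Q$ be the lattice of those $m$ for which
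$y^m$ has order zero along the $k$ components through $S$. Then $q_Q$ extends
regularly over $S$, and
\[
\dim q_Q(S)\le\dim Y-k<n-k\le\rk Q .
\]
So $Y_S=q_Q^{-1}(\overline{q_Q(S)})$ is degenerate, and it is either induced or of
smaller dimension than $Y$. Let $Y_1$ be the union of the $Y_S$. If
$\zeta\in Y^\circ$ tends to a point of $S$, then $\rho_{Y_1}(\zeta)\to0$. By
Lemma~\ref{lem:loj} there is $A\ge1$ with
\begin{equation}\label{eq:ends}
\rho_{Y_1}(\zeta)^A\le C\la x(\zeta)\ra^A/\|\zeta\|\qquad(\zeta\in Y^\circ).
\end{equation}

By induction take $\psi_2$ for $Y_1$ and $\varepsilon/(2AB)$, and put
$\psi=4\psi_1+AB\psi_2$. Its polar set is as required, and
$\psi\le\varepsilon h+C\log\la x\ra$. It suffices to check \eqref{eq:psi} where
$\eta=2\rho_Y(x,e^x)$ lies in $(0,1)$, since the case $\eta=0$ then follows from the
mean value inequality. Choose $\zeta\in Y^\circ$ with $\rho((x,e^x),\zeta)\le\eta$.

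If $\eta\le\|\zeta\|^{-B}$, then $(x,\zeta)$ is a close pair. For the corresponding
$j$, \eqref{eq:centre} and \eqref{eq:E} give $|x-p^j|\le2\|\zeta\|^{2c}\eta$. So $x$
lies inside the smaller sphere, and $4\psi_1(x)\le\log\eta+C$.

If $\eta>\|\zeta\|^{-B}$, then \eqref{eq:ends} and \eqref{eq:dist} give
$\rho_{Y_1}(x,e^x)^{AB}\le C\la x\ra^C\eta$. In both cases \eqref{eq:psi} holds, and
Lemma~\ref{lem:psh} is proved. \qed

\section{Relations among twisted forms}\label{sec:relations}

Let $k$ be a field of characteristic zero. Let $P\in k[y_1^{\pm1},\dots,y_n^{\pm1}]$ be
irreducible with $n$-dimensional Newton polytope, and let $W=\{P=0\}$. Choose a smooth
projective model $\bar W$ on which each $y_i$ is a morphism to $\PP^1$, and an snc
divisor $D=\sum D_j$ whose complement is an open subset of $W$. Let
$\tau_j=(\ord_{D_j}y_i)_i\in\ZZ^n$.

The hyperplanes $\alpha\cdot\tau_j\in\ZZ$, for $\tau_j\ne0$, and $\alpha_i\in\ZZ$ cut
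$\RR^n$ into bounded, relatively open, rational polyhedra. We call them \emph{cells},
and call the $n$-dimensional ones \emph{chambers}. For a cell $\Omega$ put
\[
\CF_\Omega=\CO\Bigl(K_{\bar W}+\sum_j\lceil\alpha\cdot\tau_j\rceil D_j\Bigr)
\quad(\alpha\in\Omega),\qquad H_\Omega=H^0(\bar W,\CF_\Omega).
\]
Thus $H_\Omega$ consists of the top forms $\omega$, regular off $D$, with
$\ord_{D_j}\omega+\alpha\cdot\tau_j>-1$ for all $j$. Over $\CC$ this says that
$y^\alpha\omega$ is square integrable. If $\Omega'$ is a face of $\Omega$, then
$\CF_{\Omega'}\subseteq\CF_\Omega$.

Let $\CH$ be the direct sum of the $H_\Omega$ over all chambers. Multiplication by
$y^m$ maps $H_\Omega$ onto $H_{\Omega-m}$, so $\CH$ is a free $k[y^{\pm1}]$-module of
finite rank. A \emph{relation} is an element of $\CH$ whose entries add up to zero as a
rational form. It is \emph{local at a vertex $v$} if it involves only chambers whose
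closure contains $v$.

\begin{prop}\label{prop:relations}
The module $\CH$ is nonzero, and every relation is a finite sum of local relations.
\end{prop}

\begin{lem}\label{lem:vanish}
If $\dim\Omega=p<n$, then $H^j(\bar W,\CF_\Omega)=0$ for $j\ge n-p$.
\end{lem}
\begin{proof}
Pass to the algebraic closure of $k$. The factors of $P$ are conjugate, so each has
$n$-dimensional Newton polytope. Let $m_1,\dots,m_p\in\ZZ^n$ span the direction of
$\Omega$. Then $y^{m_1},\dots,y^{m_p}$ are algebraically independent on every component
of $\bar W$. Take a log resolution $\pi\colon W'\to\bar W$ of $D$ on which
$(1:y^{m_1}:\dots:y^{m_p})$ is a morphism. Let $L_1$ be the pullback of the hyperplane
at infinity. It is nef of numerical dimension $p$.

For general rational $\alpha\in\Omega$ let $L_0=\sum(\alpha\cdot\tau_j)D_j$, which is
numerically trivial. Along each component of $L_1$ some $y^{m_i}$ has a pole, so the
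coefficient of $\pi^*L_0$ there is not an integer. Hence
$\lceil\pi^*L_0+\varepsilon L_1\rceil=\lceil\pi^*L_0\rceil$ for small rational
$\varepsilon>0$. Now apply Fact~\ref{fact:kv}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relations}]
Put $\mathcal C^p=\bigoplus_{\dim\Omega=p}\CF_\Omega$, with the cellular coboundary
maps, the chambers carrying the standard orientation. Let $\mathcal G$ be the sum of
the $\CF_\Omega$ inside the sheaf of rational forms. Then
\[
0\to\mathcal C^0\to\dots\to\mathcal C^n\to\mathcal G\to0
\]
is exact. Indeed, in \'etale coordinates $w$ adapted to $D$ it is the pullback of a
complex of monomial modules. The part of $\mathcal C^\bullet$ belonging to a monomial
$w^\beta dw$ computes the cohomology with compact supports of the open convex set
$\{\alpha:\beta_j+\alpha\cdot\tau_j>-1\text{ for all }j\}$. If this set is nonempty,
the cohomology is $k$ in degree $n$ and zero otherwise.

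Let $\mathcal C'$ be the complex $\mathcal C^0\to\dots\to\mathcal C^{n-1}$ and let
$\mathcal Z=\ker(\mathcal C^n\to\mathcal G)$. Then
$\HH^{n-1+j}(\mathcal C')=H^j(\mathcal Z)$, and $H^0(\mathcal Z)$ is the space of
relations. By Lemma~\ref{lem:vanish}, $\HH^n$ vanishes for every complex in degrees
$0,\dots,n-1$ whose term of degree $p$ is a direct sum of sheaves $\CF_\Omega$ with
$\dim\Omega=p$.

For a vertex $v$, the cells whose closure contains $v$ span a subcomplex
$\mathcal C'_v$. The map $\bigoplus_v\mathcal C'_v\to\mathcal C'$ is onto, and its
kernel is a complex of the kind just described. So the map is onto on $\HH^{n-1}$. The
image of $\HH^{n-1}(\mathcal C'_v)$ consists of relations local at $v$. This proves
the second assertion.

Also $H^1(\mathcal Z)=0$, so $\CH$ maps onto $H^0(\mathcal G)$. The complement of the
$D_j$ with $\tau_j\ne0$ is proper and birational over the affine variety $W$, so it
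carries a regular top form $\omega\ne0$. At any point of $\bar W$ the $\tau_j$ of the
components through it lie in one closed orthant, since the $y_i$ are morphisms. So we
can make $\alpha\cdot\tau_j$ large for all the nonzero ones at once. Hence
$\omega\in H^0(\mathcal G)$, and $\CH\ne0$.
\end{proof}

\section{Meromorphic functions with poles on one component}\label{sec:poles}

\subsection{The setting}\label{sec:setting}
Let $X$ be a smooth irreducible affine variety of dimension $d\ge2$. Let
$x\colon X\to\CC^n$ be regular, free and generically finite onto its image. Put
$k=\CC(X)$ and let $P$ be as in Section~\ref{sec:relations}. We write
\[
V=\{P=0\}\subseteq X\times(\CC^*)^n,\qquad F(z)=P(z,e^{x(z)}).
\]
Fix a basis $e_1,\dots,e_r$ of $\CH$, with $e_a$ given by a form
$\omega_a\in H_{\Omega_a}$. Since $P$ vanishes on $W$, the element $Pe_1$ is a
relation. By Proposition~\ref{prop:relations} we can write it as a finite sum
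\begin{equation}\label{eq:syzygy}
Pe_1=\sum_v\Bigl(\sum_{a,m}c_{v,a,m}\,y^me_a\Bigr),\qquad c_{v,a,m}\in k,
\end{equation}
where each inner sum is a relation and $v+m\in\overline{\Omega}_a$ in every term.

We shrink $X$, once and for all, so that the following hold. The map $x$ is finite
from $X$ to $\{g\ne0\}\subseteq\CC^n$ for a polynomial $g$. There are regular functions
$z_1,\dots,z_d$ with $dz=dz_1\wedge\dots\wedge dz_d$ nowhere zero. The nonzero
coefficients of $P$ are units and the $c_{v,a,m}$ are regular. Finally, $(\bar W,D)$
spreads out to a smooth projective family $\bar V\to X$ with a relative snc divisor
$D$, the complement $\bar V\smallsetminus D$ is open in $V$, and each $\omega_a$ is a
section of the corresponding sheaf on $\bar V$.

Write $f\preceq f'$ for $f\le C\|z\|^Cf'$, and $h$ for $h(x(z))$. For a polytope
$\Omega$ put $h_\Omega=\sup_{\alpha\in\Omega}\alpha\cdot\re x$. Let $B(z)$ be the
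coordinate ball of radius $\|z\|^{-c}$ about $z$. Here $c$ is so large that $4B(z)$ is
embedded in $X$, and on it $\|\cdot\|$ varies by a factor at most $2$ and $x$ by at
most $1$. Forms on $X$ are measured in the frame $dz_i$.

Let $Z$ be a transcendental component of $\{F=0\}$, identified with its graph in $V$.
By Lemma~\ref{lem:ax} it is Zariski dense in $V$, and by Lemmas~\ref{lem:ax}
and~\ref{lem:rank} we have $\theta\ne0$ on $V$. So $dF\ne0$ at a general point of $Z$.
Near such a point $Z$ is a fibre of the submersion $ye^{-x}$ on $V$. For a rational
top form $\omega$ on $W$ define a $(d-1)$-form $\eta(\omega)$ on $Z$ by
\[
dz\wedge\omega=\theta\wedge\eta(\omega).
\]
The map $\eta$ is injective and linear over $\CC(V)$.

\subsection{Estimating the residues}

\begin{lem}\label{lem:residue}
There are a degenerate set $Y$ and $N\ge1$ such that, for every $a$ and every
$\alpha\in\Omega_a$,
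\[
\int_{Z\cap2B(z)}\rho_Y(x,e^x)^{2N}\,|e^{\alpha\cdot x}\eta(\omega_a)|^2\preceq1 .
\]
Moreover $Z\cap2B(z)$ has bounded volume.
\end{lem}
\begin{proof}
Cover $\bar V$ by finitely many Zariski open sets $U$ with \'etale coordinates
$(z,w_1,\dots,w_{n-1})$ in which the components of $D$ are
$w_1=0,\dots,w_s=0$. Shrink them to closed semialgebraic sets $U'\subseteq U$ which
still cover $\bar V$. Each $U'$ is proper over $X$, so regular functions on $U$ are
$\preceq1$ on $U'$. We work on one $U'$, and at the end take the union of the sets $Y$
obtained.

Let $\xi$ be the frame consisting of the $dw_j/w_j$ for $j\le s$, the $dw_j$ for
$j>s$, and the $dz_i$. Write $\theta=\sum_{|I|=n}J_I\xi_I$ with $J_I$ regular on $U$,
and put $J=\max|J_I|$.

Fix $\Sigma\subseteq\{1,\dots,s\}$, and let $S$ be an irreducible component of the set
where $J=0$ and, among $w_1,\dots,w_s$, exactly the $w_j$ with $j\in\Sigma$ vanish.
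Let $Q$ be the lattice orthogonal to the $\tau_j$, $j\in\Sigma$. Then $q_Q(x,y)$
extends regularly over $S$. At each point of $S$ a nontrivial combination
$\sum c_i\theta_i$ vanishes in the frame $\xi$. Taking residues shows that
$c\in Q\otimes\CC$. So the forms $\sum m_i\theta_i$, for $m$ in a basis of $Q$, are
dependent on $S$. By Lemma~\ref{lem:rank}, $q_Q^{-1}(\overline{q_Q(S)})$ is
degenerate. Let $Y$ be the union of these finitely many varieties. On
$U'\smallsetminus D$ we have $\rho_Y\to0$ whenever $J\to0$ with $\|z\|$ bounded. So
$\rho_Y^N\preceq J$ for some $N$, by Lemma~\ref{lem:loj}.

Write $dz\wedge\omega_a=b\,\xi_1\wedge\dots\wedge\xi_{n+d-1}$. By the definition of
$H_{\Omega_a}$, we have $|y^\alpha b|\preceq|w_1\cdots w_s|^\kappa$ on $U'$ for some
$\kappa>0$. Where $|J_I|=J\ne0$ we have
$\eta(\omega_a)=\pm bJ_I^{-1}\xi_{I^c}|_Z$. So there the integrand is
$\preceq|w_1\cdots w_s|^{2\kappa}|\xi_{I^c}|^2$. This in turn is dominated by the
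pullback, under the $d-1$ coordinates indexed by $I^c$, of a density whose only
singularities are the integrable factors $|w_j|^{2\kappa-2}$. These coordinates are
$\preceq1$.

It remains to bound, independently of $z$, the number of isolated points in a fibre of
this coordinate map. The sets
\[
\{(z',y)\in V: z'\in2B(z),\ y=y^0e^{x(z')-x(z)}\},\qquad(z,y^0)\in X\times(\CC^*)^n,
\]
form a family definable in the o-minimal structure $\RR_{\mathrm{an}}$. So uniform
finiteness gives such a bound (see \cite{DM}). The same argument, with $d-1$ of the
coordinates $z_i$, bounds the volume.
\end{proof}

\subsection{Solving $\bar\partial$ with exponential decay}
The first lemma uses an elementary multiplier of Beurling--Malliavin type \cite{BM}.

\begin{lem}\label{lem:weight}
For all $\varepsilon,N>0$ there is a smooth psh function $\beta$ on $X$ with
\[
-C\log\|z\|\le\beta\le\varepsilon h-N\log\|z\|+C,\qquad
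i\partial\bar\partial\beta\le C\sum i\,dx_j\wedge d\bar x_j .
\]
Consequently, if $f$ is holomorphic on a closed irreducible subvariety of $X$ of
positive dimension and $|f|\preceq e^{-\varepsilon h}$ there, then $f=0$.
\end{lem}
\begin{proof}
The function
$\varepsilon|\re t|-N_1\log\bigl|A+|\re t|+i\operatorname{Im}t\bigr|$ is harmonic off
the imaginary axis. For $A\ge N_1/\varepsilon$ the jump of its normal derivative
across the axis is nonnegative and bounded. Let $b$ be a mollification of it. As $x$
is finite over $\{g\ne0\}$, we have $\|z\|\le C\la x\ra^{C}|g(x)|^{-C'}$. So
$\beta=\sum b(x_j)+NC'\log|g(x)|$ works for large $N_1$. For the last assertion,
$\log|f|+\beta$ tends to $-\infty$ at infinity when $N$ is large, and the maximum
principle applies.
\end{proof}

\begin{lem}\label{lem:dbar}
Let $\Pi\subseteq\RR^n$ be a polytope with $0$ in its interior, and let
$0<\lambda<1$. If $f$ is a smooth $\bar\partial$-closed $(0,1)$-form on $X$ with
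$|f|\preceq e^{-h_\Pi}$, then $f=\bar\partial v$ with
$\int_{B(z)}|v|\preceq e^{-\lambda h_\Pi}$.
\end{lem}
\begin{proof}
Let $\varrho=\log(3+|z|^2)$, with $|z|$ the norm in the embedding of $X$. Then
$\phi_0=\varrho-\frac12\log\varrho$ is strictly psh, and
$i\partial\bar\partial\phi_0$ is complete because $\log\varrho$ has bounded gradient.
Take $\beta$ from Lemma~\ref{lem:weight}, with $\varepsilon$ so small that
$\varepsilon h\le2(1-\lambda)h_\Pi$, and put
\[
\phi=2\lambda\log\sum_\alpha e^{\alpha\cdot\re x}+\beta+\phi_0,
\]
the sum being over the vertices of $\Pi$. The metric $i\partial\bar\partial\phi$ is
complete. Its eigenvalues in the frame $dz_i$ lie between $C^{-1}\|z\|^{-c_0}$ and
$C\|z\|^{c_0}$, with $c_0$ independent of $N$. So $\int|f|^2e^\phi<\infty$ for large
$N$, and Fact~\ref{fact:L2}(2) gives $v$. The bound follows from
$\phi\ge2\lambda h_\Pi-C\log\|z\|$.
\end{proof}

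\begin{prop}\label{prop:poles}
Let $Z$ be a transcendental component of $\{F=0\}$ and let $\varepsilon>0$. There are
a holomorphic function $\Psi$ on $X$, not identically zero on $Z$, and locally
integrable functions $u_1,\dots,u_r$ such that
\[
\bar\partial(u_a\,dz)=[Z]\wedge\Psi\eta(\omega_a),\qquad
\int_{B(z)}|u_a|\preceq e^{\varepsilon h-h_{\Omega_a}} .
\]
Each $u_a$ is meromorphic, with polar divisor exactly $Z$.
\end{prop}
\begin{proof}
Let $\varepsilon'>0$ be small. Apply Proposition~\ref{prop:mult} with $\varepsilon'$
and the $Y,N$ of Lemma~\ref{lem:residue}, and pull the resulting function back to $X$.
The form $\Psi\eta(\omega_a)$ is holomorphic off a proper analytic subset of $Z$ and
locally square integrable. So it extends holomorphically to a resolution of $Z$, and
$\mu=[Z]\wedge\Psi\eta(\omega_a)$ is a $\bar\partial$-closed current. Use
Lemma~\ref{lem:residue} with $\alpha$ close to each vertex of $\Omega_a$. By
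Cauchy--Schwarz, the mass of $\mu$ on $2B(z)$ is
$\preceq e^{2\varepsilon'h-h_{\Omega_a}}$.

Cover $X$ by balls $B_i=B(z^i)$ with bounded overlap, and take a subordinate partition
of unity $\chi_i$ with $|d\chi_i|\preceq1$. The integral formulas for $\bar\partial$ on
a ball give $v_i$ on $\frac32B_i$ with $\bar\partial(v_i\,dz)=\mu$ and $L^1$ norm at
most $C$ times the mass of $\mu$ on $2B_i$. The differences $v_i-v_l$ are holomorphic.
Hence $f=\sum v_i\bar\partial\chi_i$ is smooth and $\bar\partial$-closed, and
$|f|\preceq e^{2\varepsilon'h-h_{\Omega_a}}$.

Fix $\alpha_0\in\Omega_a$ and put $\Pi=\Omega_a-\alpha_0$. Since $\Omega_a$ is a
chamber, $h_\Pi\asymp h$. So
$|e^{\alpha_0\cdot x}f|\preceq e^{-(1-C\varepsilon')h_\Pi}$. By Lemma~\ref{lem:dbar},
$f=\bar\partial v$ with $\int_{B(z)}|v|\preceq e^{C\varepsilon'h-h_{\Omega_a}}$, where
the constant in the exponent does not depend on $\varepsilon'$. Take
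$u_a=\sum\chi_iv_i-v$.

The function $u_a$ is holomorphic off $Z$, and at a general point of $Z$ it has a
simple pole with nonzero residue. So $Fu_a$ is holomorphic outside codimension two,
hence everywhere.
\end{proof}

\begin{cor}\label{cor:order}
There is $\varepsilon_0>0$ such that a nonzero holomorphic function $f$ on $X$ with
$|f|\preceq e^{Ah}$, $A\ge0$, vanishes along $Z$ to order at most $A/\varepsilon_0$.
\end{cor}
\begin{proof}
For $\alpha_0\in\Omega_1$ and small $\varepsilon$, the function
$u=e^{\alpha_0\cdot x}u_1$ satisfies $\int_{B(z)}|u|\preceq e^{-2\varepsilon_0h}$ for
some $\varepsilon_0>0$. Suppose $f$ vanishes to order $T>A/\varepsilon_0$. Then $fu^T$
is holomorphic and nonzero. The mean value inequality for $|fu^T|^{1/T}$ gives
$|fu^T|\preceq e^{-T\varepsilon_0h}$, contradicting Lemma~\ref{lem:weight}.
\end{proof}

\section{Completing the proof}\label{sec:completing}

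\subsection{The generically finite case}

\begin{prop}\label{prop:key}
In the setting of Section~\ref{sec:setting}, suppose that $y$ is Kummer generic in
$\CC(V)$, and that case (a) of the Main Theorem holds for tuples of length at most
$n-d$. Then $\{F=0\}$ has at most one transcendental component.
\end{prop}
\begin{proof}
Suppose $Z_1\ne Z_2$ are two. Apply Proposition~\ref{prop:poles} to $Z_1$ and any
$\varepsilon>0$. With the notation of \eqref{eq:syzygy} put
\[
f_v=\sum_{a,m}c_{v,a,m}\,e^{(v+m)\cdot x}u_a .
\]
The inner sums in \eqref{eq:syzygy} are relations, so $\bar\partial f_v=0$. Since
$v+m\in\overline\Omega_a$, the mean value inequality gives
$|f_v|\preceq e^{\varepsilon h}$. Since the $e_a$ are a basis, we may substitute $u_a$
for $e_a$ and $e^x$ for $y$ in \eqref{eq:syzygy}. This gives
\begin{equation}\label{eq:separate}
Fu_1=\sum_vf_v\,e^{-v\cdot x}.
\end{equation}
This function vanishes on $Z_2$ and not on $Z_1$. The vertices $v$ are rational, finite
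in number and independent of $\varepsilon$. Replace $x$ by $x/M$ and $P(y)$ by
$P(y^M)$, so that they become integral. By Kummer theory $P$ remains irreducible and
$y$ remains Kummer generic. From now on we use only \eqref{eq:separate},
Lemma~\ref{lem:weight} and Corollary~\ref{cor:order}.

Let $\CM$ be the field of meromorphic functions on $X$, and let $\CM^\sharp$ be its
ultrapower over a nonprincipal ultrafilter on $\mathbb N$. Call an element
\emph{small} if it is represented by holomorphic functions $f_\nu$ with
$|f_\nu|\preceq e^{\varepsilon_\nu h}$ and $\varepsilon_\nu\to0$, the implied constants
depending on $\nu$. The small elements form a ring which contains $\CO(X)$ and all
sequences of constants. By Cauchy's estimates it is stable under the
$\partial/\partial z_j$. Let $\CK$ be its fraction field and put
\[
R=\CK[e^{\pm x_1},\dots,e^{\pm x_n}]\subseteq\CM^\sharp .
\]
Let $R_\delta$ be the $\CK$-span of the $e^{m\cdot x}$ with $\max|m_j|\le\delta$.

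By Corollary~\ref{cor:order}, the valuation $\ord_{Z_i}$ of $\CM^\sharp$ is trivial on
$\CK$, and lies between $0$ and $C\delta$ on the nonzero elements of $R_\delta$ for
$\delta\ge1$. Let $\mathfrak p_i\subseteq R$ be the prime ideal on which it is
positive. Both ideals contain $F\ne0$. Taking \eqref{eq:separate} for
$\varepsilon=1/\nu$ shows that $\mathfrak p_1\ne\mathfrak p_2$.

\begin{claim}
Each $\mathfrak p_i$ has height one.
\end{claim}
\noindent
Choose $\partial=\partial/\partial z_j$ not tangent to $Z_i$. It preserves $R_\delta$.
On the elements of $R_\delta$ of order at least $l$ along $Z_i$, the map
$f\mapsto\partial^lf\bmod\mathfrak p_i$ is $\CK$-linear, and its kernel consists of the
elements of order greater than $l$. Hence
\[
\dim_\CK R_\delta\le(C\delta+1)\dim_\CK\bigl(R_\delta/R_\delta\cap\mathfrak p_i\bigr).
\]
Letting $\delta\to\infty$, we get $\dim R\le1+\dim R/\mathfrak p_i$. This proves the
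claim.

\begin{claim}
After a monomial change of coordinates there is $s\le n-d$ such that
$\CK'=\CK[e^{\pm x_1},\dots,e^{\pm x_s}]$ is a field and $R$ is the ring of Laurent
polynomials in $e^{x_{s+1}},\dots,e^{x_n}$ over $\CK'$.
\end{claim}
\noindent
Let $\Lambda=\{m:e^{m\cdot x}\in\CK\}$, and choose coordinates in which its saturation
is $\ZZ^s\times0$. Take a minimal $\CK$-linear relation among the $e^{m\cdot x}$ and
divide it by one of its terms. Differentiating gives shorter relations. So every term
is now a constant of $\CM^\sharp$, and all exponents lie in $\Lambda$. Thus the ideal
of relations is homogeneous for the grading by $\ZZ^n/\Lambda$, which gives the
description of $R$.

Suppose $n-s<d$. There are $M\ge1$ and a small $f\ne0$ with $fe^{\pm Mx_j}$ small for
all $j\le s$. For suitable $\nu$ the function $f_\nu$ is nonzero and satisfies
$|f_\nu|\preceq e^{-\varepsilon h}$, for some $\varepsilon>0$, on every fibre of
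$(x_{s+1},\dots,x_n)$. All components of these fibres have positive dimension. So
$f_\nu=0$ by Lemma~\ref{lem:weight}, a contradiction. This proves the claim.

\medskip
Put $k_1=k(y_1,\dots,y_s)$. By Lemma~\ref{lem:ax} it embeds in $\CM\cap\CK'$ by
$y_j\mapsto e^{x_j}$. As a Laurent polynomial in $y_{s+1},\dots,y_n$ over $k_1$, $P$
is not a unit, because $F\in\mathfrak p_1$. So it is irreducible, and
$k_1\subseteq K=\CC(V)$. Let $k_2$ be the relative algebraic closure of $k_1$ in $K$.

Realize $k_2/k_1$ by a finite \'etale cover of a Zariski open subset of
$X\times(\CC^*)^s$. The graph of $(e^{x_1},\dots,e^{x_s})$ is Zariski dense there, so
every component of the cover over the graph is a main component. By case (a) for
length $s$ there is only one. Hence the minimal polynomial of a generator of $k_2/k_1$
is irreducible over $\CM$, therefore over $\CM^\sharp$, and therefore over $\CK'$. So
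$k_2\otimes_{k_1}\CK'$ is a field. As $K/k_2$ is regular, $K\otimes_{k_1}\CK'$ is a
domain. It contains $R/(F)$, so $(F)$ is prime. By the first claim
$\mathfrak p_1=(F)=\mathfrak p_2$, a contradiction.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:mainproof}
We may assume that there is a main component. Then $x$ is free: if $m\cdot x$ were
constant, $y^m$ would be constant on that component, hence on $V$, contrary to Kummer
genericity.

\medskip
\noindent\emph{Case (a).} We use induction on $n$. For $n=0$ the statement is that an
irreducible variety is analytically irreducible. Let $n\ge1$ and put $k_0=\CC(x)$, so
that $\trdeg k_0\ge1$.

We first choose $t_1,\dots,t_l\in K^*$, $l\ge1$, with three properties: $K=k_0(y,t)$;
the tuple $(y,t)$ is Kummer generic; and its ideal of relations over $k_0$ is generated
by one Laurent polynomial with $(n+l)$-dimensional Newton polytope. Take a
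transcendence basis $t_1,\dots,t_{l-1}$ over $k_0(y)$. After subtracting general
constants successively, each $t_j$ has a simple zero along a divisor on which $y$ and
the earlier $t_i$ are units. Let $t^*$ be a primitive element of $K$ over
$k_0(y,t_1,\dots,t_{l-1})$, let $\sigma=\sum y_i+\sum_{j<l}t_j$, and put
$t_l=t^*+c'\sigma-c$ with $c,c'\in\CC$ very general. Then $t_l$ also has such a simple
zero, so $(y,t)$ is Kummer generic.

If the Newton polytope had smaller dimension, there would be integers $a_i,b_j,b$, not
all zero, such that
\[
\partial t_l=b\,t_l,\qquad\text{where }
\partial=\sum a_iy_i\frac{\partial}{\partial y_i}
+\sum_{j<l}b_jt_j\frac{\partial}{\partial t_j}.
\]
This condition is affine in $(c,c')$. If it held identically we would have $b=0$ and
$\partial\sigma=0$, so all the integers would vanish. Hence a very general choice
avoids these countably many conditions.

Shrink $V$ so that the $t_j$ are units. Consider $V'=V\times\CC^l$, with coordinates
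$w$ on $\CC^l$, and with the tuples $(x,w)$ and $(y,t)$. It is birational to a
hypersurface as in Section~\ref{sec:setting}, with $\CC(X)=k_0(w)$ and
$d=\trdeg k_0+l\ge2$. Since $(n+l)-d<n$, Proposition~\ref{prop:key} applies, so $V'$
has at most one main component.

The set $\{y=e^x,\ t=e^w\}$ is a covering space of $\{y=e^x\}$. Let $Z'$ be a component
of it over a main component $Z$ of $V$. The tuple $(x,w)$ is free on $Z'$, because no
nontrivial monomial in $(y,t)$ is constant on $Z$. Also $\dim Z'\ge\dim V-n$. By
Lemma~\ref{lem:ax}, $Z'$ is a main component of $V'$. Hence $Z$ is unique.

\medskip
\noindent\emph{Case (b).} Let $P$ be the irreducible relation satisfied by $y$ over
$k$. After a monomial change of coordinates, $P$ involves only $y_1,\dots,y_{n'}$ and
has $n'$-dimensional Newton polytope. Forgetting the remaining $x_i$ and $y_i$ maps
main components injectively to main components, so we may assume $n'=n$.

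If (a) holds we are done. Otherwise $y$ satisfies an irreducible relation over the
relative algebraic closure $k_0$ of $\CC(x)$ in $k$. It stays irreducible over $k$, so
we may take it to be $P$. Then $K$ is a regular extension of $k_0(y)$. Thus, after
shrinking, $V$ is smooth and surjective with connected fibres over a model of
$k_0(y)$, and the main components of the two varieties correspond. So we may assume
that $k=k_0$.

Let $X$ be a model of $k$ and let $d=\dim X$. A main component has positive dimension,
so $n+d-1=\dim V\ge n+1$ by Lemma~\ref{lem:ax}. Hence $d\ge2$, and we conclude by
Proposition~\ref{prop:key} and case (a). \qed

\subsection{Proof of Theorem~\ref{thm:intro} and Corollary~\ref{cor:intro}}
The ring $\CE$ is the group ring over $\CC[z]$ of the polynomials without constant
term. So we can write $F=P(z,e^x)$ with $x$ a free tuple of polynomials and
$P\in\CC[z][y^{\pm1}]$.

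Let $F$ be irreducible. We may assume that $P$ is not a polynomial in $z$ times a
monomial. Every $P(z,y^M)$ is irreducible, so $y$ is Kummer generic in the function
field of $V=\{P=0\}$. By Lemma~\ref{lem:ax}, each transcendental component of
$\{F=0\}$ gives a main component of the smooth locus of $V$. Case (b), with
$k=\CC(z)$, shows that there is at most one. At its general point $\theta\ne0$ on $V$,
by Lemmas~\ref{lem:ax} and~\ref{lem:rank}, so $dF\ne0$ there. This proves
Theorem~\ref{thm:intro}.

Now let $F\ne0$ be arbitrary, and let $K$ be the function field of an irreducible
factor of $P$. If the factor lies in $\CC[z]$, or if a nontrivial monomial in $y$ is
constant in $K$, then it contributes only algebraic components. Otherwise the group
generated by $y$ has finite index in its saturation in $K^*/\CC^*$, since $K^*/\CC^*$
embeds in a free group of divisors. So after replacing $x$ by $x/M$ for suitable $M$,
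the tuple $y$ is Kummer generic for each of the remaining factors. Such factors are
irreducible in $\CE$. By Lemma~\ref{lem:ax}, two of them which are not associates
share no transcendental component. Collect the factors without a transcendental
component in $F_0$. Then (i) follows from Theorem~\ref{thm:intro}, and (ii) follows by
comparing divisors. \qed

\section{An example}\label{sec:example}

We show that algebraic components cannot be excluded from Theorem~\ref{thm:intro}. Let
\[
F=\sin(\pi z_1)+z_2\sin(\pi z_1^2).
\]
This has degree one in $z_2$, and its two coefficients are coprime in $\CE$, because
$z_1$ and $z_1^2$ are $\QQ$-linearly independent. So $F$ is irreducible. Its zero set
consists of the infinitely many lines $z_1=k$, $k\in\ZZ$, and of one transcendental
component, the graph of the meromorphic function $-\sin(\pi z_1)/\sin(\pi z_1^2)$.

When all exponents are linear, Lemma~\ref{lem:ax} shows that an algebraic component
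either is a hyperplane or lies in the zero set of every coefficient. Hyperplanes do
occur: the irreducible function $e^{z_1}-1+z_1e^{z_2}$ vanishes on $z_1=0$. We do not
address whether an irreducible $F$ with linear exponents, not a function of a single
linear form up to a unit, can have infinitely many of them. For
$F=f(z_1)+z_2g(z_1)$, with $f$ and $g$ coprime exponential sums, this is Shapiro's
conjecture on common zeros (see \cite{DMT}).

\begin{thebibliography}{99}

\bibitem{AG} V.~Avanissian and R.~Gay, \emph{Sur une transformation des fonctionnelles
analytiques et ses applications aux fonctions enti\`eres de plusieurs variables},
Bull. Soc. Math. France \textbf{103} (1975), 341--384.

\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971),
252--268.

\bibitem{BD} C.~A.~Berenstein and M.~A.~Dostal, \emph{The Ritt theorem in several
variables}, Ark. Mat. \textbf{12} (1974), 267--280.

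\bibitem{BY} C.~A.~Berenstein and A.~Yger, \emph{Ideals generated by
exponential-polynomials}, Adv. Math. \textbf{60} (1986), 1--80.

\bibitem{BM} A.~Beurling and P.~Malliavin, \emph{On Fourier transforms of measures with
compact support}, Acta Math. \textbf{107} (1962), 291--309.

\bibitem{DMT} P.~D'Aquino, A.~Macintyre and G.~Terzo, \emph{From Schanuel's Conjecture
to Shapiro's Conjecture}, Comment. Math. Helv. \textbf{89} (2014), 597--616.

\bibitem{DT} P.~D'Aquino and G.~Terzo, \emph{A theorem of complete reducibility for
exponential polynomials}, arXiv:1206.6743.

\bibitem{Dem} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online
book, 2012.

\bibitem{DM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal
structures}, Duke Math. J. \textbf{84} (1996), 497--540.

\bibitem{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems},
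Birkh\"auser, 1992.

\bibitem{EP} G.~R.~Everest and A.~J.~van der Poorten, \emph{Factorisation in the ring of
exponential polynomials}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1293--1298.

\bibitem{FMZ} C.~Fuchs, V.~Mantova and U.~Zannier, \emph{On fewnomials, integral points,
and a toric version of Bertini's theorem}, J. Amer. Math. Soc. \textbf{31} (2018),
107--134.

\bibitem{GSW} J.~Guo, C.-L.~Sun and J.~T.-Y.~Wang, \emph{A truncated second main theorem
for algebraic tori with moving targets and applications}, arXiv:2103.16087.

\bibitem{JM} S.-Y.~Jow and E.~Miller, \emph{Multiplier ideals of sums via cellular
resolutions}, arXiv:math/0703299.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{NWY} J.~Noguchi, J.~Winkelmann and K.~Yamanoi, \emph{The second main theorem
for holomorphic curves into semi-abelian varieties II}, Forum Math. \textbf{20} (2008),
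469--503.

\bibitem{PS} Y.~Peterzil and S.~Starchenko, \emph{Algebraic and o-minimal flows on
complex and real tori}, Adv. Math. \textbf{333} (2018), 539--569.

\bibitem{Ram} C.~P.~Ramanujam, \emph{Remarks on the Kodaira vanishing theorem},
J. Indian Math. Soc. \textbf{36} (1972), 41--51.

\bibitem{R1} J.~F.~Ritt, \emph{A factorization theory for functions
$\sum_{i=1}^na_ie^{\alpha_ix}$}, Trans. Amer. Math. Soc. \textbf{29} (1927), 584--596.

\bibitem{R2} J.~F.~Ritt, \emph{On the zeros of exponential polynomials}, Trans. Amer.
Math. Soc. \textbf{31} (1929), 680--686.

\bibitem{Z} B.~Zilber, \emph{Pseudo-exponentiation on algebraically closed fields of
characteristic zero}, Ann. Pure Appl. Logic \textbf{132} (2005), 67--95.

\end{thebibliography}

\end{document}
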